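\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\sF{\mathcal{F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title{Truchet curves and their scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The cycles of corner percolation are the curves of a random Truchet tiling. We show that large cycles, parametrized by length, converge to Jordan curves in the level sets of additive Brownian motion. This proves a conjecture of Pete. The limiting curves have Hausdorff dimension $(1+\sqrt{17})/4$. The proofs run Hooper's renormalization of the tilings backwards.
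\end{abstract}
\maketitle

\section{Preliminary remarks}
The model in this article has been studied under two names. It is T\'oth's corner percolation, analyzed by Pete \cite{Pete}, and it belongs to a family of Truchet tilings renormalized by Hooper \cite{Hooper}. Hooper used his renormalization to decide whether the curves close up. We use it to find the shape of the large ones.

The parts of the renormalization that we need are derived again below, in different coordinates. We import one theorem about the model, and only in the last subsection: almost surely every curve is closed \cite[Theorem 2]{Hooper}.

\section{Introduction}
A {\em Truchet tile} is a unit square carrying two disjoint arcs, each joining the midpoints of two adjacent sides. We draw the arcs as straight {\em segments}, so a tile is specified by their common slope $\pm1$. Given $\omega,\omega'\in\{\pm1\}^\Z$, put the tile of slope $\omega_m\omega'_{m'}$ on each square $[m,m+1]\times[m',m'+1]$. The segments link up into disjoint simple {\em curves}.

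Fix $p,p'\in(0,1)$. Let $\omega$ be the stationary Markov chain in which $\omega_0$ is a fair sign and each letter repeats the previous one with probability $p$. Let $\omega'$ be an independent chain with parameter $p'$. Corner percolation is the case $p=p'=\frac12$. Throughout,
$$d=\frac{1+\sqrt{17}}{2},\qquad \mu=\frac{p}{1-p},\qquad \mu'=\frac{p'}{1-p'}.$$

A {\em loop} is a continuous map $\gamma:\R\to\R^2$ together with a period $L>0$, its {\em duration}. The distance between two loops is
$$|L-L'|+\sup_t|\gamma(Lt)-\gamma'(L't)|.$$
The {\em $n$-scaling} of a closed curve of the tiling is the loop obtained by dividing distances by $n^2$ and spending time $1/(\kappa n^d)$ on each segment. Here $n\geq1$ is real, and $\kappa=\kappa(p,p')>0$ is the constant of Lemma \ref{lem:cocycle}.

\begin{theorem}[Large Curve Theorem]
\label{thm:large}
Let $e$ be a vertical edge of the square grid. Start the curve through $e$ at the midpoint of $e$, in a direction chosen by a fair coin, and translate the starting point to the origin. Conditioned on the curve having diameter at least $n^2$, its $n$-scaling converges in law as $n\to\infty$. Almost surely the limit is a simple loop of Hausdorff dimension $d/2=1.2807\ldots$
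\end{theorem}

To identify the limit, let $f$ and $g$ be independent Brownian motions started at $0$, with variances $\mu$ and $\mu'$ per unit time. The field $f(x)-g(y)$ is called {\em additive Brownian motion}. For $u\in\R$ set
$$Z(u)=\{(x,y)\in(0,\infty)^2~:~f(x)=g(y)+u\},$$
and let $\Gamma(u)$ be the set of all Jordan curves contained in $Z(u)$.

\begin{theorem}[Dimension Theorem]
\label{thm:dimension}
Fix $u$. Almost surely, every compact connected subset of $Z(u)$ with more than one point is a simple arc or a Jordan curve, and has Hausdorff and box dimension $(1+\sqrt{17})/4$.
\end{theorem}

The curves of the tiling are level curves too, and each has a {\em level} in $\Z+\frac12$. (See Section \ref{sect:height}.) Write $\Gamma_n(h)$ for the set of $n$-scalings of the closed curves of level $h$. By a {\em test function} we mean a continuous function on loops which does not depend on the starting point or the direction, and which for some $0<a<b$ vanishes unless the loop lies in $[a,b]^2$ and has diameter at least $a$.

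\begin{theorem}[Level Set Theorem]
\label{thm:level}
Fix $u$. The curves in $\Gamma(u)$ have parametrizations as simple loops, determined by $f$ and $g$, with the following property. If $h_n\in\Z+\frac12$ and $h_n/n\to u$, then for every test function $F$,
$$\sum_{\gamma\in\Gamma_n(h_n)}F(\gamma)\longrightarrow\sum_{\gamma\in\Gamma(u)}F(\gamma)\qquad\textrm{in law.}$$
\end{theorem}

The parametrization is given by equation \eqref{eq:W}. The limit in Theorem \ref{thm:large} is obtained by weighting the curves of $\Gamma(u)$ by duration and integrating over $u$; see equation \eqref{eq:Q}. Theorems \ref{thm:dimension} and \ref{thm:level} concern a fixed level, and we make no claim about exceptional ones.

Here is the idea of the proofs. Hooper's collapsing map deletes every occurrence of $-+$ from $\omega$ and $\omega'$. This destroys the curves with four segments and shortens the other closed curves. Suppose we apply it $k=\lfloor\eps n\rfloor$ times.
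\begin{enumerate}
\item A curve of diameter about $n^2$ becomes a polygon with a bounded number of sides. The polygon can be read from the oscillations of $f$ and $g$ larger than $\eps$, and it locates the original curve to within about $\eps^2n^2$.
\item To undo a collapse, we insert words of independent random lengths. As the collapses are undone, the conditional expectation of the final length of the curve is a martingale, computed by a $2\times2$ cocycle.
\item One insertion affects every place where the curve crosses a given line, so different parts of the curve do not grow independently. But the polygon has about $\eps^{-d}$ sides, and it crosses any one grid line at most about $\eps^{-2}$ times. Because $d>2$, the martingale barely moves.
\end{enumerate}
So for small $\eps$, the polygon nearly determines both where the curve goes and how long it takes.

\subsection{Motivation}
For $p=p'=\frac12$, Pete \cite{Pete} proved that all curves are closed and found two exponents. The tail of the diameter of the curve through a given edge has exponent $(5-\sqrt{17})/4$, and the expected length of a typical curve grows with its diameter with exponent $(1+\sqrt{17})/4$. His arguments use a height function whose scaling limit is additive Brownian motion.

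Earlier, Dalang and Mountford \cite{DM01} had constructed a Jordan curve in the boundary of each excursion set of additive Brownian motion from a fixed level. Pete conjectured in \cite[\S7]{Pete} that large cycles have a scaling limit, that the limit is a simple loop, and that it is the Dalang--Mountford curve. Theorems \ref{thm:large} and \ref{thm:level} prove the convergence, identify the limits as the Jordan curves of the level sets, and add convergence of the parametrization by length.

Pete's length exponent suggests the value of the dimension, but a first moment cannot bound a dimension from below. The best previous upper bound that we know of comes from \cite{DM21}, where the whole boundary of an excursion set is shown to have dimension $\frac14\big(1+\sqrt{13+4\sqrt5}\big)\approx1.421$. Theorem \ref{thm:dimension} gives the Hausdorff dimension of the Dalang--Mountford curves. This remains so when $f$ and $g$ are two-sided, since the theorem applies in each open quadrant and the axes have dimension one.

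Several ingredients come from earlier work. The collapsing map, its effect on curves, its action $p\mapsto1/(2-p)$ on Markov measures, and the use of a cocycle to compute expected lengths are due to Hooper \cite{Hooper}; see also \cite{Hooper13}. The divisions of Section \ref{sect:divisions} are the extrema of Neveu and Pitman \cite{NP}, which also underlie the renormalization of diffusions in a random potential \cite{LMF,Cheliotis}. The linking of cells in Section \ref{sect:cells} is the usual device for the mountain climbers' problem \cite{GPY}. The length martingale is modeled on that of a multitype branching process \cite{KS}.

\subsection{Outline}
Section \ref{sect:levels} describes curves as level sets and cuts the quadrant into cells. Section \ref{sect:renormalization} uses the collapsing map to show that, at a given level, large curves pass through each cell at most once. Both sections are deterministic. In Section \ref{sect:random} we estimate the length of such a passage. Section \ref{sect:limit} takes the limit and proves the three theorems.

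\section{Truchet curves as level sets}
\label{sect:levels}

\subsection{The height function}
\label{sect:height}
Let $X:\R\to\R$ be the continuous function with $X(0)=0$ and slope $\omega_m$ on $[m,m+1]$. Define $Y$ from $\omega'$ in the same way. On each tile, $X(x)-Y(y)$ is affine with corner values $t-1,t,t,t+1$ for some $t\in\Z$. It equals $t\pm\frac12$ exactly on the two segments. So the curves of the tiling are the components of the sets
$$\{(x,y)~:~X(x)=Y(y)+h\},\qquad h\in\Z+\tfrac12.$$
We call $h$ the {\em level} of the curve, and $X(x)=Y(y)+h$ the {\em height} of its point $(x,y)$. Once $h$ is fixed, heights along the $y$-axis are always measured by $Y+h$.

For the walks $X$ and $Y$, we call the intervals $[m,m+1]$ {\em steps} and the integers {\em vertices}. A vertex is a {\em valley} if the adjacent letters read $-+$, and a {\em peak} if they read $+-$. Valleys and peaks are {\em turning} vertices, and consecutive turning vertices bound a {\em run}. We identify the vertices of $X$ with vertical lines and those of $Y$ with horizontal lines.

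A {\em crossing} is a point where a curve meets one of these lines. Along a curve, crossings alternate between vertical and horizontal lines, and the height changes by $\frac12$ from each to the next.

\subsection{Background on divisions}
\label{sect:divisions}
In the rest of this section, $f$ and $g$ are any continuous functions on $[0,\infty)$. A {\em rise} of $f$ in an interval is a difference $f(t)-f(s)$ with $s<t$ in the interval. A {\em fall} is a rise of $-f$.

\begin{definition}
Let $\eps\geq0$. An {\em $\eps$-division} of $f$ is a sequence $0\leq x_0<x_1<\cdots$ tending to infinity with the following properties.
\begin{itemize}
\item On $[0,x_0]$ we have $f\leq f(x_0)$, and no fall exceeds $\eps$.
\item For even $i$ we have $f(x_i)-f(x_{i+1})>\eps$. On $[x_i,x_{i+1}]$ the function stays between these two values, and no rise exceeds $\eps$.
\item For odd $i$ the same holds for $-f$.
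\end{itemize}
The intervals $[x_i,x_{i+1}]$ are the {\em slopes} of the division.
\end{definition}

\begin{lemma}[Stability of divisions]
\label{lem:stable}
Let $\eps>0$. Suppose $f$ is unbounded above and below, and its values at distinct local extrema never differ by $0$ or $\eps$. Suppose $f_n\to f$ locally uniformly, $\eps_n\to\eps$, and $(x_{i,n})_i$ is an $\eps_n$-division of $f_n$. Then $f$ has a unique $\eps$-division $(x_i)$, and $x_{i,n}\to x_i$ for every $i$.
\end{lemma}
\begin{proof}
Beyond any time, $f$ has rises and falls exceeding $2\eps$. By induction on $i$, each sequence $(x_{i,n})_n$ is bounded. A subsequential limit $(x_i)$ satisfies the definition, except that at first we only know $|f(x_i)-f(x_{i+1})|\geq\eps$. The $x_i$ are local extrema, so this inequality is strict.

It remains to prove uniqueness. Let $T$ be the infimum of those $t$ for which some fall in $[0,t]$ exceeds $\eps$. For any $\eps$-division, $x_0\leq T<x_1$ and $f(x_0)$ is the maximum of $f$ on $[0,x_1]$. Since local maxima have distinct values, $x_0$ is the only maximizer of $f$ on $[0,T]$. The same argument for $-f$ on $[x_0,\infty)$ determines $x_1$, and so on.
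\end{proof}

\subsection{Cells}
\label{sect:cells}
Let $(x_i)$ and $(y_j)$ be $\eps$-divisions of $f$ and $g$. Let $Z=\{f(x)=g(y)+u\}$, and assume that no point $(x_i,y_j)$ lies in $Z$. A {\em cell}, or {\em $\eps$-cell}, is a rectangle $c=[x_i,x_{i+1}]\times[y_j,y_{j+1}]$. It is {\em interior} if $i,j\geq1$. Its {\em overlap} is $I\cap J$, where
$$I=f([x_i,x_{i+1}])\quad\textrm{and}\quad J=g([y_j,y_{j+1}])+u.$$
We write $o(c)$ for the length of the overlap, and call $c$ {\em live} if $o(c)>\eps$. A {\em door} of $c$ is a side which meets $Z$. Two cells are {\em linked} if they share a door.

\begin{lemma}[Linked cells]
\label{lem:cells}
The following statements hold.
\begin{enumerate}
\item A cell which meets $Z$ has exactly two doors. On them, $Z$ is at the heights given by the two endpoints of the overlap.
\item Distinct cells which contain a common point of $Z$ are linked.
\item Two linked cells are either both live, or are both not live and have the same overlap.
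\end{enumerate}
\end{lemma}
\begin{proof}
The four sides of a cell correspond to the four distinct endpoints of $I$ and $J$. A side meets $Z$ exactly when its endpoint lies in the other interval. This gives (1). Statement (2) holds because $Z$ avoids the corners.

For (3), by symmetry suppose the common door is vertical and $f$ has a maximum $t$ there. The two cells have the same $J$, which contains $t$. Their intervals $I$ and $I'$ both have top endpoint $t$ and length greater than $\eps$. If $\min J<t-\eps$, both cells are live. Otherwise both overlaps equal $[\min J,t]$.
\end{proof}

\section{Renormalization of curves}
\label{sect:renormalization}
It is convenient to anchor the sequences on the left. In this section we assume that $\omega_m=\omega'_m=+$ for all $m\leq0$. We also assume that the walks have infinitely many turning vertices, and that this remains true after any number of the collapses defined next.

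\subsection{The collapsing map}
To {\em collapse} $X$, delete the two steps adjacent to each valley and close up the gaps, leaving the steps $[m,m+1]$ with $m\leq0$ in place. The steps which are not deleted are {\em kept}, and their heights do not change. We write $X^{(k)}$ and $Y^{(k)}$ for the walks after $k$ collapses. They and their tiling make up {\em stage $k$}.

A vertex of stage $k+1$ separates two kept steps of stage $k$. Between those steps lies a word $(-+)^j$ with $j\geq0$, and $j\geq1$ if the vertex is a valley. The $2j+1$ vertices of this word are the {\em children} of the given vertex. Exactly $j$ of them are valleys, because an endpoint of a kept step is never a valley.

The next lemma restates the analysis of curves in \cite[\S5]{Hooper}.

\begin{lemma}[Passages]
\label{lem:passage}
Each curve of stage $k+1$ lifts to a curve of stage $k$ with the same level. Its segments are retained in order, and a crossing of a line with $2j+1$ children is replaced by a {\em passage} of $4j+1$ crossings. The passage crosses each child once. Its other crossings lie on a single perpendicular line, which bounds the kept step containing the original crossing and is not turning. Its heights are at most that of the original crossing, and at most $1$ below it.

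A curve of stage $k$ which is not a lift has four segments, and its heights fill an interval of length $\frac12$.
\end{lemma}
\begin{proof}
Consider a crossing of a vertical line at height $t$. Its $y$-coordinate is the midpoint of a kept step. At stage $k$, the endpoint of this step at height $t-\frac12$ is not turning, so the walk continues down to $t-\frac32$. While $x$ traverses one copy of $-+$, the coordinate $y$ therefore moves through that endpoint to height $t-1$ and returns. This takes four segments. Repeating it $j$ times gives the passage. Horizontal lines are symmetric.

Now take a segment of stage $k$ in a tile with at least one deleted step. In terms of height, the segment covers the lower half of one step $\sigma$ and the upper half of the other step $\tau$. If $\sigma$ is kept, then $\tau$ is deleted and the segment lies in a passage. Suppose $\sigma$ is deleted. If the upper endpoint of $\tau$ is a peak, the curve circles the intersection of this peak line with the valley line of $\sigma$, using four segments. If not, the next step above $\tau$ is kept, and again the segment lies in a passage.
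\end{proof}

We call the crossings in a passage the {\em children} of the crossing they replace, and speak of {\em descendants} at lower stages.

The {\em mark} of a peak is its first child, which is a peak of the same height. The {\em mark} of a valley is its second child, which is a valley one unit lower. By iterating, each turning vertex of stage $K$ receives a mark at every lower stage. The resulting vertices of stage $0$ are the {\em $K$-marks}. For $k<K$, every $K$-mark is a $k$-mark.

\subsection{The Strand Theorem}
Fix a level $h$. Since $h\notin\Z$, no curve meets an integer point, so Section \ref{sect:cells} applies to $X$ and $Y$.

\begin{theorem}[Strands]
\label{thm:strands}
The $K$-marks form $K$-divisions of $X$ and $Y$. For the resulting cells and the curves of level $h$, the following statements hold.
\begin{enumerate}
\item A cell $c$ is live if and only if a curve of stage $K$ passes through the corresponding product of runs. In that case there is one such piece of curve. It is straight and has $2(o(c)-K)$ segments.
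\item In a live cell, exactly one piece of a curve of stage $0$ joins the two doors. We call it the {\em strand} of the cell. It is the part of the lift of the straight piece which lies between marked lines. Strands of linked live cells share an endpoint.
\item A curve whose heights vary by more than $K$ passes through cells only along strands.
\item Let $k<K$ and let $c$ be a live $K$-cell. There is a unique sequence of distinct live $k$-cells in $c$, each linked to the next, which leads from one door of $c$ to the other. The strand of $c$ is the concatenation of their strands.
\end{enumerate}
\end{theorem}

We call the sequence in (4) the {\em $k$-itinerary} of $c$.

\subsection{Proof of the Strand Theorem}
We claim that at stage $k\leq K$, the marks coming from stage $K$ form a $(K-k)$-division. This is clear for $k=K$. In going down one stage, each vertex has the height of its parent or one less, and order is preserved. So rises and falls grow by at most one. Marked peaks keep their height and marked valleys drop by exactly one. The claim follows by induction.

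In particular, if a slope has range $[s,t]$, then the corresponding run of stage $K$ has range $[s+K,t]$. The ranges of two runs therefore meet exactly when the cell is live, and then they meet in an interval of length $o(c)-K$. This proves (1).

By Lemma \ref{lem:passage}, a lifted curve crosses the mark of a turning line once for each crossing of that line, and nowhere else. So a curve which survives $K$ collapses passes through the cells exactly as its image passes through the products of runs. This produces one piece joining the doors of each live cell, and these pieces fit together as stated in (2).

A curve which does not survive has four segments at some stage $j<K$. Each lift enlarges its range of heights by at most one, so at stage $0$ the range has length at most $j+\frac12<K$. Such a curve cannot join the doors of a live cell. This completes (2) and proves (3).

The strand of $c$ lies on a curve which survives $k$ collapses, and it begins and ends on $k$-marks. So it is a concatenation as in (4). Conversely, the strands of any sequence as in (4) form a piece of curve in $c$ joining its doors. By (2), this is the strand of $c$. \qed

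\section{Lengths in random tilings}
\label{sect:random}
Let $P_p$ be the law of the sequence with $\omega_m=+$ for $m\leq0$, in which each later letter repeats the previous one with probability $p$. In this section $(\omega,\omega')$ has law $P_p\times P_{p'}$. Positive constants $C$ and $c_0$ may change from line to line. They depend on $p$, $p'$ and the order of any moment being taken, but not on the level, the stage or the cell.

\subsection{Undoing a collapse}
Let $\lambda\geq1$ be a vertex of the collapsed walk, with $2j+1$ children. Set $G_\lambda=j-1$ if $\lambda$ is a valley, and $G_\lambda=j$ otherwise.

\begin{proposition}
\label{prop:insert}
Under $P_p$, the collapsed sequence has law $P_{\tilde p}$, where $\tilde p=1/(2-p)$. The variables $G_\lambda$ are independent of it and of each other, and $\P(G_\lambda=i)=(1-z)z^i$ with $z=(1-p)^2$.
\end{proposition}
\begin{proof}
Prescribe the kept letters $\eta_0=+,\eta_1,\ldots,\eta_m$ and the numbers $G_1,\ldots,G_m$. The transitions leading from $\eta_{\lambda-1}$ to $\eta_\lambda$ have probability
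$$pz^{G_\lambda},\qquad(1-p)z^{G_\lambda}\qquad\textrm{or}\qquad p^2(1-p)z^{G_\lambda},$$
according as $\lambda$ is not turning, a peak or a valley. If $\eta_m=-$, there is a further factor $p$, since the next letter must be $-$ for $\eta_m$ to be kept. In that case there is one more peak than there are valleys, and otherwise the numbers are equal. So we may redistribute the factors of $p$ to give each turning vertex the weight $p(1-p)z^{G_\lambda}$. Finally, $p=\tilde p(1-z)$ and $p(1-p)=(1-\tilde p)(1-z)$.
\end{proof}

Thus a collapse replaces $\mu$ by $\mu+1$, and the assumptions of Section \ref{sect:renormalization} hold almost surely. The runs of $X^{(k)}$ have geometric lengths with mean $\mu+k+1$. Let $\sF_k$ be the $\sigma$-algebra generated by stage $k$. It grows as $k$ decreases. In passing from stage $k+1$ to stage $k$, a vertical line has
\begin{equation}
\label{eq:G}
\E G_\lambda=\frac1{(\mu+k)(\mu+k+2)}\quad\textrm{and}\quad\E|G_\lambda-\E G_\lambda|^s\leq\frac{C}{(k+1)^2}\quad(s\geq2).
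\end{equation}
The same holds for horizontal lines, with $\mu'$. Let $a_k$ be the average of the two means, so that $a_k=k^{-2}+O(k^{-3})$.

\subsection{The length cocycle}
A {\em string} of stage $K$ is a set of consecutive crossings on one curve of that stage. We require their number to be positive and even. We also require each coordinate of each crossing to be at least the first turning vertex of the corresponding walk. By Lemma \ref{lem:passage}, the descendants of a string form a string at each lower stage. So Proposition \ref{prop:insert} applies to every line they cross.

Let $A$ be an $\sF_K$-measurable string of stage $K\geq1$. Let $\ell_k$ be the number of its descendants at stage $k$, and $v_k$ the number of those which lie on valley lines. If $\nu_\lambda$ of the descendants at stage $k+1$ lie on the line $\lambda$, then Lemma \ref{lem:passage} gives
$$v_k=v_{k+1}+\sum_\lambda\nu_\lambda G_\lambda\quad\textrm{and}\quad\ell_k=\ell_{k+1}+4v_k.$$
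Half of the crossings are on vertical lines, so the sum has conditional mean $a_k\ell_{k+1}$. Define $\alpha_0=1$, $\beta_0=0$ and
$$\beta_{k+1}=\beta_k+4\alpha_k,\qquad\alpha_{k+1}=\alpha_k+a_k\beta_{k+1}.$$
Then $M_k=\alpha_k\ell_k+\beta_kv_k$ satisfies $M_0=\ell_0$ and
\begin{equation}
\label{eq:increment}
M_k-M_{k+1}=\beta_{k+1}\sum_\lambda\nu_\lambda(G_\lambda-\E G_\lambda).
\end{equation}
So $M_K,M_{K-1},\ldots,M_0$ is a martingale.

\begin{lemma}[Growth of the cocycle]
\label{lem:cocycle}
There is a $\kappa>0$ such that $\beta_k\sim\kappa k^d$ and $\alpha_k\sim\frac d4\kappa k^{d-1}$.
\end{lemma}
\begin{proof}
For $k\geq1$, the column vector $U_k=(k\alpha_k,\beta_k)$ is positive and satisfies
$$U_{k+1}=\Big(I+\frac1k\begin{bmatrix}1&1\\4&0\end{bmatrix}+O(k^{-2})\Big)U_k.$$
The displayed matrix has eigenvalues $d$ and $1-d$, with left eigenvectors $(d,1)$ and $(1-d,1)$. The number $(d,1)\cdot U_k$ is comparable to $|U_k|$, so each step multiplies it by $1+d/k+O(k^{-2})$. Hence it is asymptotic to a positive multiple of $k^d$. The number $t_k=(1-d,1)\cdot U_k$ then satisfies $t_{k+1}=(1+\frac{1-d}k)t_k+O(k^{d-2})$, so $t_k=O(k^{d-1})$. Therefore $k^{-d}U_k$ converges to a positive multiple of the right eigenvector $(d/4,1)$.
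\end{proof}

\subsection{Fluctuations}
To use \eqref{eq:increment} we must bound the multiplicities $\nu_\lambda$. Let $w_k$ be the number of distinct lines which carry a descendant of $A$ at stage $k$, and let $r_k$ be the number of these which are valleys. Set
$$N_k=kw_k+k^2r_k+2k^2\quad\textrm{and}\quad H_k=k^{d-2}N_k.$$
Between two crossings of one line, a string crosses a perpendicular turning line. Peaks and valleys alternate, so at stage $k\geq1$ we have
\begin{equation}
\label{eq:multiplicity}
\nu_\lambda\leq2r_k+2\leq2N_k/k^2.
\end{equation}

We will use the Burkholder--Rosenthal inequality \cite[Theorem 21.1]{Burkholder}. For martingale differences $\xi_i$, write $V_s=\sum_i\E\big[|\xi_i|^s\,\big|\,\textrm{past}\big]$. Then for $q\geq2$,
\begin{equation}
\label{eq:rosenthal}
\E\max_m\Big|\sum_{i\leq m}\xi_i\Big|^q\leq C\,\E\big[V_2^{q/2}+V_q\big].
\end{equation}

\begin{lemma}[Fluctuation Lemma]
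\label{lem:fluct}
Condition on $\sF_K$. Then $\E N_k\leq N_K$ for $k\leq K$, and for each $q\geq2$,
$$\Big\|\max_{k\leq K}|M_k-M_K|\Big\|_q\leq C\sqrt{H_K(M_K+H_K)}.$$
\end{lemma}
\begin{proof}
All variables below have finite moments, by induction on $K-k$.

We first treat $N_k$. In this paragraph, sums run over the $w_{k+1}$ lines met at stage $k+1$. The lines met at stage $k$ are their children, together with certain sides of kept steps, which are not valleys. The lines met in either direction form an interval, and each of these kept steps has an endpoint in that interval. So at most four of the sides are not already among the children. Therefore
$$r_k=r_{k+1}+\sum_\lambda G_\lambda\quad\textrm{and}\quad w_k\leq w_{k+1}+2r_k+4.$$
Since $k(k+2)\E G_\lambda\leq1$, these give
$$N_k\leq N_{k+1}+k(k+2)\sum_\lambda(G_\lambda-\E G_\lambda).$$
This proves the first statement.

Let $N^*=\max_kN_k$. Reveal the $G_\lambda$ one at a time, stage after stage. For the differences $k(k+2)(G_\lambda-\E G_\lambda)$, equation \eqref{eq:G} gives
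$$V_s\leq C\sum_{k=1}^Kk^{2s-2}w_k\leq CK^{2s-2}N^*.$$
By \eqref{eq:rosenthal}, the number $x=\|N^*\|_q$ satisfies $x\leq N_K+CKx^{1/2}+CK^{2-2/q}x^{1/q}$. As $N_K\geq K^2$, we conclude that $\|N^*\|_q\leq CN_K$.

Now consider the differences in \eqref{eq:increment}, and let $M^*=\max_kM_k$. By Lemma \ref{lem:cocycle} and \eqref{eq:multiplicity}, the lines of stage $k\geq1$ satisfy
$$\beta_k\nu_\lambda\leq Ck^{d-2}N^*\quad\textrm{and}\quad\sum_\lambda\beta_k\nu_\lambda=\beta_k\ell_k\leq CkM^*.$$
Because $d>2$, for $s\geq2$ we obtain
$$V_s\leq C\sum_{k=1}^Kk^{-2}\,(k^{d-2}N^*)^{s-1}\,kM^*\leq C(K^{d-2}N^*)^{s-1}M^*.$$
Let $y$ be the norm in the statement, so that $\|M^*\|_q\leq M_K+y$. By \eqref{eq:rosenthal} and H\"older's inequality,
$$y\leq CH_K^{1/2}(M_K+y)^{1/2}+CH_K^{1-1/q}(M_K+y)^{1/q}\leq C\sqrt{H_K(M_K+H_K+y)}.$$
Solving for $y$ finishes the proof.
\end{proof}

We also need to know that a string rarely has very few descendants.

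\begin{lemma}[Positivity Lemma]
\label{lem:positive}
For each $\eta>0$ there is a $\zeta>0$ such that, for all large $K$ and all strings with $v_K\geq1$, we have $\P(\ell_0<\zeta K^d\mid\sF_K)\leq\eta$.
\end{lemma}
\begin{proof}
For $1\leq k\leq K$ we have $v_k\geq1$, $w_k\leq\ell_k$ and $r_k\leq v_k$. Hence $H_k\leq CM_k$ and $M_k\geq c_0k^d$.

Fix a small $\theta>0$ and an integer $m$, and suppose $\theta^mK\geq1$. Let $K_i=\lceil\theta^iK\rceil$. Call $i\in\{1,\ldots,m\}$ {\em good} if
$$M_{K_i}\geq\tfrac12M_{K_{i-1}}\quad\textrm{and}\quad N_{K_i}\leq C_1N_{K_{i-1}}.$$
Given $\sF_{K_{i-1}}$, Lemma \ref{lem:fluct} bounds the second moment of $M_{K_i}$ by $CM_{K_{i-1}}^2$. By the Paley--Zygmund inequality, the first condition has probability at least $2c_0$. By Markov's inequality, the second fails with probability at most $1/C_1$, and we take $C_1=1/c_0$. These constants do not depend on $\theta$ or $m$. So some $i$ is good, except with probability $(1-c_0)^m$.

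At the first good $i$ we have $H_{K_i}\leq C\theta^{d-2}M_{K_i}$. Condition on that stage. By Lemma \ref{lem:fluct} and Chebyshev's inequality,
$$\ell_0\geq\tfrac12M_{K_i}\geq\tfrac12c_0\theta^{md}K^d,$$
except with probability $C\theta^{d-2}$. Choose $\theta$ and $m$ so that $(1-c_0)^m+C\theta^{d-2}\leq\eta$.
\end{proof}

\subsection{The length of a strand}
Fix a level and indices $i,j\geq1$, and let $c$ be the $K$-cell with these indices. Let $S(c)$ be the number of segments in its strand. For $1\leq k<K$ define
$$S_k(c)=\sum_{c'}\Big(2\alpha_k\big(o(c')-k\big)+\tfrac12\beta_k\Big),$$
where $c'$ runs over the $k$-itinerary of $c$. We set $S(c)=S_k(c)=0$ when $c$ is not live.

\begin{proposition}
\label{prop:length}
The following statements hold.
\begin{enumerate}
\item $\|S(c)\|_q\leq CK^d$ for each $q\geq2$ and all $K\geq1$.
\item $\E|S(c)-S_k(c)|\leq C(k/K)^{(d-2)/2}K^d$.
\item Let $\eta$ and $\zeta$ be as in Lemma \ref{lem:positive}, and let $k$ be large. The probability that $c$ is live, has at least four cells in its $k$-itinerary, and has $S(c)<\zeta k^d$ is at most $\eta$.
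\end{enumerate}
\end{proposition}
\begin{proof}
We work on the $\sF_K$-measurable event that $c$ is live. Let $A$ consist of the crossings of its straight piece at stage $K$, with one more added if needed to make their number even. This is a string, because $c$ is interior. It has at most two crossings on valley lines. Its size is at most $2\rho+2$, where $\rho$ is the length of a specified run of $X^{(K)}$, and $\|\rho\|_q\leq CK$. So
$$\|M_K(A)\|_q\leq CK^d\quad\textrm{and}\quad\|N_K(A)\|_q\leq CK^2.$$
Every crossing on the strand descends from $A$, so Lemma \ref{lem:fluct} gives (1).

At stage $k$, the strand corresponds to a polygonal path with one straight side for each cell $c'$ of the itinerary. The path has $\sum_{c'}2(o(c')-k)$ segments, and its corners lie alternately on valleys and peaks. Remove its two end crossings, and one more at an end if needed for parity. What remains is an $\sF_k$-measurable string $B$, or is empty, in which case we let $\ell_0(B)=M_k(B)=0$. Then
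$$|M_k(B)-S_k(c)|\leq Ck^d.$$
The crossings of the strand are the descendants of $B$ and some descendants of the removed crossings. Each removed crossing lies in a string of size two, so it has at most $Ck^d$ descendants in conditional expectation. Thus $\E|S(c)-\ell_0(B)|\leq Ck^d$.

Since $B$ consists of descendants of $A$, we have $N_k(B)\leq N_k(A)$ and $M_k(B)\leq M_k(A)$. These have means at most $CK^2$ and $CK^d$. By Lemma \ref{lem:fluct} and the Cauchy--Schwarz inequality,
$$\E|\ell_0(B)-M_k(B)|\leq C\sqrt{k^{d-2}K^2\cdot K^d}.$$
Adding the three errors gives (2).

If the itinerary has at least four cells, then $B$ contains two consecutive corners, and so a crossing of a valley line. As $S(c)\geq\ell_0(B)$, Lemma \ref{lem:positive} gives (3).
\end{proof}

\section{Passing to the limit}
\label{sect:limit}
Fix $u$, a sequence of values $n\to\infty$, and levels with $h_n/n\to u$. We continue to use the law $P_p\times P_{p'}$. By the invariance principle for finite Markov chains, the functions
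$$f_n(x)=X(n^2x)/n\quad\textrm{and}\quad g_n(y)=Y(n^2y)/n$$
converge in law to the Brownian motions $f$ and $g$. Taking a separate copy of the tiling for each $n$, we may assume that the convergence is almost sure and locally uniform. From now on, $\eps$ and its variants range over $1,\frac12,\frac14,\ldots$

Almost surely, the Brownian paths have the following properties.
\begin{enumerate}
\item[(B1)] They are unbounded above and below. The values of $f$ and $g+u$ at their local extrema are all distinct, and no two differ by any $\eps$.
\item[(B2)] For any $b,\eta>0$ and all small $\eps$, each path has a rise and a fall exceeding $\eps$ in every subinterval of $[0,b]$ of length $\eps^{2-\eta}$. It has neither in any subinterval of length $\eps^{2+\eta}$.
\end{enumerate}
The second part of (B1) holds because the difference of extreme values over two disjoint rational intervals, or of two independent paths, has no atoms. The first part of (B2) follows from independence of increments and the Borel--Cantelli lemma, and the second from H\"older continuity. By (B2), for small $\eps$ the slopes in any bounded window have lengths between $\eps^{2+\eta}$ and $\eps^{2-\eta}$, and $x_0,y_0\leq\eps^{2-\eta}$.

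By Lemma \ref{lem:stable}, the rescaled $\lfloor\eps n\rfloor$-marks converge to the $\eps$-divisions of $f$ and $g$. We match Brownian cells with discrete cells by their indices. Liveness, doors and links are decided by strict inequalities between extreme values. So for any finite family of cells, they agree with their discrete versions for all large $n$. By statement (4) of Theorem \ref{thm:strands}, the same is true of itineraries. In particular, a live $\eps_0$-cell has an {\em $\eps$-itinerary} for each $\eps<\eps_0$.

\subsection{Limits of strands}
Let $c$ be an interior live $\eps_0$-cell. Let $L_n(c)$ be the number of segments in the corresponding discrete strand, divided by $\kappa n^d$. Summing over the $\eps$-itinerary of $c$, define
\begin{equation}
\label{eq:W}
W_\eps(c)=\frac12\sum_{c'}\Big(d\,\eps^{d-1}\big(o(c')-\eps\big)+\eps^d\Big)\quad\textrm{and}\quad L(c)=\lim_{\eps\to0}W_\eps(c).
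\end{equation}
These quantities are set to zero for cells which are not live.

\begin{proposition}
\label{prop:L}
Almost surely, $L(c)$ exists and lies in $(0,\infty)$ for every interior live cell $c$. For each choice of $\eps_0$ and indices, $L_n(c)\to L(c)$ in probability. Moreover, almost surely for any $b,\eta>0$ and all small $\eps$,
\begin{equation}
\label{eq:max}
L(c')\leq\eps^{d-\eta}\quad\textrm{for every interior $\eps$-cell $c'\subset[0,b]^2$.}
\end{equation}
\end{proposition}
\begin{proof}
Let $k=\lfloor\eps n\rfloor$. By Lemma \ref{lem:cocycle} and the stability of itineraries, $S_k(c)/(\kappa n^d)\to W_\eps(c)$ almost surely. By Proposition \ref{prop:length}(2), this variable is within $C\eps^{(d-2)/2}$ of $L_n(c)$ in mean. Since $\eps$ is arbitrary, $L_n(c)$ is Cauchy in probability. By Fatou's lemma, its limit is within $C\eps^{(d-2)/2}$ of $W_\eps(c)$ in mean. These bounds are summable, so $W_\eps(c)$ converges almost surely to the same limit.

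An itinerary of $c$ joins heights which differ by $o(c)$, while the oscillation of $f$ on its cells tends to zero with $\eps$. So it has at least four cells when $\eps$ is small. For each $\eps$, Proposition \ref{prop:length}(3) shows that $L(c)>0$ almost surely on this event.

Finally, Proposition \ref{prop:length}(1) gives $\|L(c')\|_q\leq C\eps^d$ for an $\eps$-cell with given indices. Take $q$ large. The Borel--Cantelli lemma then gives $L(c')\leq\eps^{d-\eta}$ for all small $\eps$ and all indices up to $\eps^{-3}$. By (B2), this includes all cells in $[0,b]^2$.
\end{proof}

Rescale the discrete strand of $c$ as in the $n$-scaling, to get a path $\gamma_{c,n}$ on $[0,L_n(c)]$. We extend paths to later times by stopping them.

\begin{proposition}
\label{prop:paths}
The paths $\gamma_{c,n}$ converge uniformly, in probability, to an injective path $\gamma_c:[0,L(c)]\to c\cap Z(u)$ determined by $f$ and $g$. It is the concatenation of the paths of the cells in any itinerary of $c$. The paths of two distinct interior live $\eps_0$-cells share one endpoint if the cells are linked, and have no other point in common.
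\end{proposition}
\begin{proof}
Any subsequence has a further subsequence along which all of the countably many $L_n(c')$ converge almost surely. We argue along it.

The durations $L(c')$ in the $\eps$-itinerary add up to $L(c)$, since this holds for the discrete strands. They divide $[0,L(c)]$ into intervals of positive length. For large $n$ and all $t$ in the interval of $c'$, the point $\gamma_{c,n}(t)$ lies in the discrete version of $c'$ or of a neighbor in the itinerary. The diameters of these cells tend to zero with $\eps$, so the paths are uniformly Cauchy. The limit lies in $Z(u)$ and maps the interval of $c'$ into $c'$, for every $\eps$. This determines it from $f$ and $g$. Concatenation and the sharing of endpoints pass to the limit.

Suppose $\gamma_c(s)=\gamma_c(t)$. The times $s$ and $t$ belong to two cells of the $\eps$-itinerary with a common point of $Z(u)$. By Lemma \ref{lem:cells}, these cells are equal or linked. A cell has only two doors, so they are equal or consecutive. Then $|s-t|\leq2\eps^{d-\eta}$ by \eqref{eq:max}, and hence $s=t$.

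If instead $\gamma_c(s)=\gamma_{\tilde c}(t)$ with $\tilde c\neq c$, the two $\eps$-cells are linked through a common door of $c$ and $\tilde c$. They are therefore the end cells of their itineraries at that door. Letting $\eps\to0$ shows that $s$ and $t$ are the corresponding endpoints.
\end{proof}

\subsection{The dimension}
We now check that the paths $\gamma_c$ account for every continuum in the level set.

\begin{lemma}
\label{lem:continua}
Let $\Lambda\subset Z(u)$ be compact and connected. Suppose that $f(x)$ varies by more than $\eps$ on $\Lambda$, and that $\Lambda\subset(x_1,\infty)\times(y_1,\infty)$, where $x_1$ and $y_1$ come from the $\eps$-divisions. Then $\Lambda$ is covered by the paths of the live $\eps$-cells which it meets.
\end{lemma}
\begin{proof}
Let $\eps'<\eps$. Finitely many $\eps'$-cells meet $\Lambda$, and by Lemma \ref{lem:cells} they are connected by links. If one were not live, all would have the same overlap, and $f(x)$ would vary by at most $\eps'$ on $\Lambda$. So all are live, and for large $n$ their discrete strands lie on a single curve.

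This curve visits the discrete version of every such cell. So if $\eps'$ is small and $n$ is large, its heights vary by more than $\eps n$. By statements (3) and (4) of Theorem \ref{thm:strands}, each of our $\eps'$-cells belongs to the itinerary of a live $\eps$-cell $c$, and hence meets $\gamma_c$. Now let $\eps'\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
Let $\Lambda\subset Z(u)$ be compact and connected, with more than one point. For small $\eps_0$, one of its projections contains a whole slope, and Lemma \ref{lem:continua} applies. By Proposition \ref{prop:paths}, the union of the paths of finitely many $\eps_0$-cells is a disjoint union of arcs and Jordan curves. So $\Lambda$ is an arc or a Jordan curve. It lies in finitely many paths $\gamma_c$ and contains a subarc of one of them.

By \eqref{eq:W}, the $\eps$-itinerary of $c$ has at most $2\eps^{-d}W_\eps(c)=O(\eps^{-d})$ cells. They cover $\gamma_c$, and their sides are at most $\eps^{2-\eta}$. So the upper box dimension is at most $d/(2-\eta)$.

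For the lower bound, push Lebesgue measure forward by $\gamma_c$. Every subarc gets positive mass. A set of diameter at most $\eps^{2+\eta}$ meets at most nine $\eps$-cells in $c$, and each occurs at most once in the itinerary. By \eqref{eq:max}, the set has mass at most $9\eps^{d-\eta}$. The mass distribution principle shows that every subarc has Hausdorff dimension at least $(d-\eta)/(2+\eta)$. Let $\eta\to0$.
\end{proof}

\subsection{The curves of one level}
\begin{proof}[Proof of Theorem \ref{thm:level}]
A cycle of linked interior live cells gives a simple loop, by concatenating their paths. By Lemma \ref{lem:continua} and Proposition \ref{prop:paths}, every curve in $\Gamma(u)$ arises this way for all small $\eps$. The resulting parametrization does not depend on $\eps$, apart from the starting point and direction.

Let $F$ be a test function with constants $a\leq1$ and $b$. Choose $\eps$ so that $[0,x_0]$, $[0,y_0]$ and all slopes meeting $[0,b+1]$ are shorter than $a/10$. The same then holds for the discrete slopes meeting $[0,b]$, when $n$ is large. A loop in $[a,b]^2$ of diameter at least $a$ meets only interior cells, and one of its projections contains a whole slope.

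So every loop which contributes to either sum comes from a cycle of interior live $\eps$-cells in $[0,b+1]^2$. For $\Gamma_n(h_n)$ this is Theorem \ref{thm:strands}(3), and for $\Gamma(u)$ it is Lemma \ref{lem:continua}. There are finitely many such cycles, and they agree with the discrete ones for large $n$. By Proposition \ref{prop:paths}, the loop of each cycle converges. Hence the sums converge in probability.

This proves the theorem under $P_p\times P_{p'}$. For the stationary chains, condition on the first nonnegative indices at which $\omega$ and $\omega'$ equal $+$. From those indices on, the sequences have laws $P_p$ and $P_{p'}$. Moving the origin there changes $h_n$ by a constant and translates the rescaled loops by $O(n^{-2})$. Since the loops converge one by one, neither change affects the limit.
\end{proof}

\subsection{The curve through an edge}
To prove Theorem \ref{thm:large} we take expectations in Theorem \ref{thm:level} and sum over levels. The next lemma allows this.

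\begin{lemma}
\label{lem:UI}
Fix $0<a\leq1<b$. Let $T_n(h)$ be the total duration of the loops in $\Gamma_n(h)$ which lie in $[1,b]^2$ and have diameter at least $a$. Under $P_p\times P_{p'}$, with $C$ depending also on $a$ and $b$,
$$\E\,T_n(h)^2\leq C\quad\textrm{and}\quad\E\,T_n(h)\leq\frac{C}{1+(h/n)^2}.$$
\end{lemma}
\begin{proof}
Let $\eps\geq1/n$ and $k=\lfloor\eps n\rfloor$. Let $E_\eps$ be the event that $f_n$ and $g_n$ have both a rise and a fall exceeding $\eps$ in every subinterval of $[0,b]$ of length $a/2$. Let $D_\eps$ be the number of $k$-marks of the two walks in $[0,bn^2]$.

Whatever its past, a walk has a rise and a fall exceeding $2k$ in its next $Ck^2$ steps with probability at least $\frac12$. Also with probability at least $\frac12$, it needs at least $c_0k^2$ steps to move by $k/2$, and one such move is completed within every slope. Iterating these facts gives
$$\P(E_\eps^c)\leq Ce^{-c_0/\eps^2}\quad\textrm{and}\quad\P(D_\eps\geq i)\leq Ce^{-c_0\eps^2i}.$$

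On $E_\eps$, the curves counted by $T_n(h)$ have heights varying by more than $k$. They consist of strands of $k$-cells with indices $1\leq i,j\leq D_\eps$. Use the largest $\eps$ for which $E_\eps$ holds. If there is none, use the trivial bound $T_n(h)\leq Cn^4$. By H\"older's inequality and Proposition \ref{prop:length}(1),
$$\|T_n(h)\|_2\leq Cn^4e^{-c_0n^2}+C\sum_\eps\sum_{i,j\geq1}\eps^de^{-c_0/\eps^2}e^{-c_0\eps^2\max(i,j)}\leq C.$$

Finally, $T_n(h)=0$ unless $\max_{[0,b]}|f_n|+\max_{[0,b]}|g_n|\geq|h|/n$. These maxima have bounded fourth moments, so the Cauchy--Schwarz inequality gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
We return to the stationary chains. Almost surely the curve through $e$ is closed \cite[Theorem 2]{Hooper}. Let $\gamma_{e,n}$ be its $n$-scaling, started as in the theorem.

For a loop $\gamma$, let $\gamma^t=\gamma(t+\cdot)-\gamma(t)$, and let $z(\gamma)$ be the lower left corner of its bounding rectangle. Fix a continuous $\phi$ on $\R^2$ with integral one, positive on $(1,2)^2$ and zero elsewhere. Let $F\geq0$ be a bounded Lipschitz function on loops which vanishes unless the diameter lies in a given compact subset of $(0,\infty)$. Since directions are chosen by a fair coin, we may assume that $F$ is unchanged by reversing time. Then
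$$\widetilde F(\gamma)=\phi\big(z(\gamma)\big)\int_0^LF(\gamma^t)\,dt$$
is a test function, bounded by a multiple of the duration $L$.

For each vertical edge of the grid, take the $n$-scaling $\gamma$ of the curve started at its midpoint, and form $\phi(z(\gamma))F(\gamma^0)$. Let $\Sigma_n$ be the sum of these numbers. We compute its mean in two ways. By translation invariance and a Riemann sum for $\phi$,
$$\E\Sigma_n=(1+o(1))\,n^4\,\E F(\gamma_{e,n}).$$
On the other hand, every second crossing of a curve is on a vertical edge, and moving the starting point by two segments changes $F$ by $O(n^{-2})$. Grouping the terms by curves gives, for suitable $a$ and $b$,
$$\Sigma_n=\frac{\kappa n^d}2\sum_{h\in\Z+\frac12}\Big(\sum_{\gamma\in\Gamma_n(h)}\widetilde F(\gamma)+O\big(n^{-2}T_n(h)\big)\Big).$$

The variable $\Sigma_n$ depends only on letters with index at least $\lfloor n^2\rfloor$. On these letters, the density of $P_p\times P_{p'}$ with respect to the stationary law tends uniformly to one. So we may take the mean of the last expression under $P_p\times P_{p'}$. Write $h=\lfloor nu\rfloor+\frac12$, which turns the sum over $h$ into $n\int du$. By Theorem \ref{thm:level} and the first bound of Lemma \ref{lem:UI}, the means converge for each $u$. The second bound gives dominated convergence. We obtain
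\begin{equation}
\label{eq:Q}
\lim_{n\to\infty}n^{3-d}\,\E F(\gamma_{e,n})=\frac\kappa2\int_\R\E\sum_{\gamma\in\Gamma(u)}\phi\big(z(\gamma)\big)\int_0^{L}F(\gamma^t)\,dt\,du.
\end{equation}
Write the right side as $\int F\,dQ$, where the measure $Q$ gives equal weight to both directions. By Theorems \ref{thm:dimension} and \ref{thm:level}, $Q$ is carried by simple loops of dimension $d/2$.

The measure $Q$ is not zero. Indeed, with positive probability $f(x)-g(y)$ exceeds $1$ on a small square and is less than $-1$ on the boundary of a larger concentric square in $(1,2)^2$. For $|u|<1$ and large $n$, a closed curve of level $h_n$ then separates the two. By Theorem \ref{thm:level}, with positive probability $\Gamma(u)$ has a member in $(1,2)^2$.

It remains to condition on the diameter. Let $R$ be the diameter of the unscaled curve through $e$. Equation \eqref{eq:Q} holds as $n\to\infty$ through the reals. Replacing $n$ by a fixed multiple of $n$ shows that the image of $Q$ under $\diam$ is homogeneous under dilations. So this image has no atoms, and it charges $[1,\infty)$.

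Equation \eqref{eq:Q} also gives $\P(r\leq R<2r)\leq Cr^{(d-3)/2}$ for $r\geq1$. Since $R<\infty$ and $d<3$, we may sum over dyadic scales to get
$$n^{3-d}\,\P(R\geq sn^2)\leq Cs^{(d-3)/2}\qquad(s\geq1).$$
So no mass escapes to infinite diameter, and $0<Q(\diam\geq1)<\infty$. It follows from \eqref{eq:Q} that the law of $\gamma_{e,n}$, given $R\geq n^2$, converges to $Q(\,\cdot\mid\diam\geq1)$.
\end{proof}

\end{document}
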